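\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ew}{\mathbf E_w}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{div}

\title{Gaussian free field fluctuations of tilted random Lipschitz functions under an infinitesimal force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider integer-valued Lipschitz functions on the honeycomb or square lattice, with a weight $\mathbf c\ge1$ per flat edge. Such a function is held near a tilted plane by springs outside a planar domain $D$, and pushed by a smooth random force too weak to change its limit shape. We prove that, for every $\mathbf c\ge1$ and almost every slope, its fluctuations converge to the Gaussian free field (GFF) in $D$ with zero boundary values. The stiffness is the Hessian of the surface tension, which we show to be positive definite wherever it exists. The same holds for every periodic convex Lipschitz potential on $\Z^2$. The proof uses no exact solution, reflection symmetry or small coupling constant. It shows that a Cram\'er--Rao inequality is saturated, by combining lattice translations with the FKG inequality. The problem without the force remains open.
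\end{abstract}

\tableofcontents

\section{Introduction}

\paragraph{Background and main results}

A rough two-dimensional height function is expected to converge to the GFF, with a stiffness given by the second derivative of its surface tension. A basic test case is the model of integer functions $h$ that change by at most one along each edge, with the weight
\[
W(h)=\prod_{\langle x,y\rangle}\mathbf c^{\,\mathbb I\{h(x)=h(y)\}} .
\]
On the honeycomb lattice with flat boundary values, Karrila~\cite{Kar} proved logarithmic variance for $1\le\mathbf c\le2$ and bounded variance for $\mathbf c>2+\sqrt3$. At a generic slope the model is instead rough for all $\mathbf c\ge1$, by a theorem of Sheffield~\cite{She}. The GFF should then appear at every temperature. We prove this after an infinitesimal perturbation of the model.

Draw the honeycomb lattice as a brick wall on the vertex set $\Z^2$. Given a slope $s$ and an even $N$, put $s_N=\lfloor Ns\rfloor/N$. Consider Lipschitz functions for which $\varphi(x)=h(x)-s_N\cdot x$ is $N$-periodic, and sample one with probability proportional to
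\begin{equation}\label{eq:model}
W(h)\,\exp\Big(-\frac1{2N^2}\sum_x\kappa(x/N)\varphi(x)^2+\frac{\eps}{N}\sum_xF(x/N)\varphi(x)\Big).
\end{equation}
Sums and products are over one period. The spring constant $\kappa$ tends to $0$ in $D$ and to $\infty$ outside $\overline D$, so it acts as a boundary condition. The function $F$ is smooth, and consists of a deterministic part that bends the surface slightly and a much smaller Gaussian part. Section~\ref{sec:setup} specifies both.

\begin{theorem}[Theorem~\ref{thm:main} and Proposition~\ref{prop:hessian}; special case]\label{thm:intro}
Consider the honeycomb or square lattice, any $\mathbf c\ge1$, and a domain $D$ with Lipschitz boundary and $\overline D\subset(0,1)^2$. At almost every allowed slope $s$, the surface tension has a positive definite Hessian $\Sigma$. For such $s$, the parameters in~\eqref{eq:model} can be chosen depending on $N$, with $\eps\to0$, so that the following holds. For every continuous periodic $\rho$, the conditional law given $F$ of
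\[
\frac1{N^2}\sum_x\rho(x/N)\big(h(x)-\E h(x)\big)
\]
converges in probability to the centred normal law of variance $\int\rho\,G_D\rho$. Here $G_D$ is the inverse of $-\Div(\Sigma\nabla)$ in $D$ with zero boundary values.
\end{theorem}

The force per site is $o(1/N)$. The limit shape is therefore still the plane of slope $s$, and the covariance is the one predicted for the unperturbed model. However, the force moves the mean height by much more than the size of the fluctuations. The theorem thus does not settle the unperturbed conjecture, and it says nothing about slope zero.

\paragraph{Related literature}

For integer heights, the GFF limit is known for dimers~\cite{Ken,KOS}, for weakly interacting dimers~\cite{GMT}, and for the discrete Gaussian model at high temperature~\cite{BPR}. At zero slope it was recently obtained for ranges of the six-vertex model~\cite{DKLM,ADHLM,OA1}, and for Lipschitz functions on the triangular lattice with $1\le\mathbf c\le\sqrt2$~\cite{OA2}.

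The closest results for tilted surfaces are those of Laslier and Lubetzky. They proved the GFF limit for the low-temperature solid-on-solid model, first with an auxiliary potential~\cite{LL1} and then without it~\cite{LL2}, by expanding around the dimer model. At high temperature, logarithmic lower bounds at any slope are proved in~\cite{OS}. Our perturbation is of a different kind from that in~\cite{LL1}, and in exchange for it we need no restriction on the temperature or the convex potential. Apart from the FKG inequality, our only input on random surfaces is the qualitative theory of~\cite{She}. For real heights with uniformly convex potentials the GFF limit is classical~\cite{NS}.

\paragraph{Some core ideas and novelties}

We add a little white noise to the surface and study its Fisher information $J(g)$ with respect to a shift by a function $g$. Equality in the Cram\'er--Rao inequality forces a Gaussian law, a principle going back to Stam~\cite{Sta}. It is therefore enough to bound both the variance and $J$ from above, with sharp constants.

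The variance is a derivative of the mean with respect to the force, so its average over the force can be read from the limit shape. This use of a random field is in the spirit of Aizenman and Wehr~\cite{AW}.

The bound on $J$ is harder, since integer heights cannot be shifted by a small amount. But translating a curved surface horizontally changes its height by a directional derivative of its shape. Through the noise, this cannot be told apart from a deterministic shift, which gives the sharp bound for a three-dimensional space of functions $g$. The FKG inequality then makes $J$ submodular, as in the Beurling--Deny criterion. The sharp bound hence passes to maxima and minima, and so to all piecewise linear functions. Combining translates by maxima and minima is familiar from Aubry--Mather theory; here it is applied to Fisher information.

\part{General aspects}

\section{The random model and its surface tension}

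\subsection{Definitions and known results}

Fix integers $k,K\ge1$. Orient the edges of $\Z^2$ in the coordinate directions. Each edge $e$ carries a convex function $V_e:\Z\to[0,\infty]$, infinite outside $[-K,K]$, and the family $(V_e)$ is $k\Z^2$-periodic. The weight of $h:\Z^2\to\Z$ is $W(h)=\exp(-\sum_eV_e(\nabla_eh))$. Let $U$ be the interior of the polygon of slopes of functions with all $V_e(\nabla_eh)$ finite. We assume $U\neq\emptyset$.

The model of the Introduction has $V_e(j)=|j|\log\mathbf c$ for $|j|\le1$. For the honeycomb lattice, we give each edge missing from the brick wall the potential $0$ on $[-3,3]$, which imposes no new constraint.

Throughout, $N$ is a multiple of $k$. We say that $h$ has \emph{winding} $\omega\in\Z^2$ if $h(x+Nz)=h(x)+\omega\cdot z$ for all $x,z\in\Z^2$. Its weight is then computed over one period. Let $Z_N(\omega)$ be the total weight of such functions modulo constants.

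We use the following results of Sheffield~\cite[Chapters 7--9]{She}. ``Invariant'' refers to translations by $k\Z^2$.
\begin{itemize}
\item[(S1)] The surface tension $\sigma(p)$ is the least specific free energy of an invariant gradient measure of slope $p$. It is convex and continuous on $\overline U$, infinite outside, and strictly convex on $U$.
\item[(S2)] For $p\in U$ the minimizer $\mu_p$ is unique. It is a gradient Gibbs measure with trivial tail.
\item[(S3)] Take the weights $W$ on a square of side $N$. The \emph{empirical profile} of $h$ is the joint law of a uniform position $y$ and the gradients of $h$ seen from near $Ny$. Together with $h(N\cdot)/N$, it satisfies a large deviation principle at speed $N^2$. The rate is the integral over $y$ of the specific free energy of the measure at $y$, provided that this measure is invariant and its slope is the gradient of the shape. Otherwise the rate is infinite.
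\end{itemize}
Statement (S3) carries over to the torus with winding $\omega_N$, where $\omega_N/N\to p\in U$. For the upper bound, cut the torus open, which changes weights by $e^{O(N)}$. For the lower bound, take a shape of the right periodicity with slopes in a compact subset of $U$. Configurations close to it can be made periodic by changing a thin boundary layer, and such shapes are dense in energy by (S1). In particular,
\begin{equation}\label{eq:sigma}
-N^{-2}\log Z_N(\omega_N)\to\sigma(p).
\end{equation}

\subsection{The Hessian is non-degenerate}

By Alexandrov's theorem, almost every $s\in U$ admits an expansion
\begin{equation}\label{eq:alex}
\sigma(s+p)=\sigma(s)+\nabla\sigma(s)\cdot p+\tfrac12\,p\cdot\Sigma p+o(|p|^2).
\end{equation}
Strict convexity alone would allow $\Sigma=0$ almost everywhere.

\begin{proposition}\label{prop:hessian}
Whenever~\eqref{eq:alex} holds, $\Sigma$ is positive definite.
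\end{proposition}

This follows from a reflection principle on the torus, a variant of the cluster swapping of~\cite{She}. A vector of $\Z^2$ is \emph{primitive} if its coordinates are coprime.

\begin{lemma}\label{lem:fold}
Let $m=9K$. For all $N$ and $\omega$,
\[
\sum_{z\ \mathrm{primitive}}Z_N(\omega+mz)\,Z_N(\omega-mz)\le2\,Z_N(\omega)^2 .
\]
\end{lemma}

\begin{proof}
Let $h,h'$ have windings $\omega\pm mz$, with $z$ primitive or zero. Put $S=h+h'$ and $\Delta=h-h'$. Given $\nabla S$, the weight of the pair is a product over edges of functions of $\nabla_e\Delta\in\nabla_eS+2\Z$. Each factor is even, is non-increasing in $|\nabla_e\Delta|$ by convexity, and vanishes beyond $2K$. It is thus a positive combination of indicators of $\{|\nabla_e\Delta|\le\ell_e\}$ with $\ell_e\le2K$.

Fix $\nabla S$ and $(\ell_e)$. We count the functions $\Delta$ obeying these constraints modulo constants in $2m\Z$, which counts each gradient $2m$ times. Fix also the $N$-periodic function $\Phi=\operatorname{dist}(\Delta,2m\Z)$. It suffices to prove two claims.
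\begin{itemize}
\item[(a)] At most one pair $\pm z\ne0$ is compatible with these data.
\item[(b)] There are no more solutions of winding $2mz$ than of winding $0$.
\end{itemize}

Call an edge $e=\langle x,y\rangle$ \emph{even} if $\Phi(x)+\Phi(y)\le\ell_e$, and \emph{odd} if $2m-\Phi(x)-\Phi(y)\le\ell_e$. On such an edge both values of $\Delta$ lie within $2K$ of the same even, respectively odd, multiple of $m$. We call this multiple the \emph{level} of the edge. Reflecting either value about the level preserves the constraint on $e$. The levels of two such edges on a common face differ by at most $8K<m$, and so agree.

Suppose that $\Delta$ has winding $2mz\neq0$. Choose $\gamma,\gamma'\in\Z^2$ with $\gamma$ primitive, $z\cdot\gamma=0$ and $z\cdot\gamma'=1$. Then $\Delta$ is a function on the cylinder $\Z^2/N\gamma\Z$, and it increases by $2m$ under the translation $T$ by $N\gamma'$. For $a\in m\Z$, the edges with $\Delta(x)\le a<\Delta(y)$ have level $a$ and separate the two ends of the cylinder. Their duals thus contain a cycle around it. So the torus carries both an even and an odd closed dual path in the class of $\gamma$. Even and odd dual paths never meet, while closed paths in non-parallel classes do. This proves (a).

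A \emph{wall} is a connected component of even or odd dual edges that contains a cycle around the cylinder. The walls depend only on the fixed data and $z$. They are linearly ordered, say as $(B_i)_{i\in\Z}$ with $TB_i=B_{i+n}$. Choose simple cycles $C_i\subset B_i$ around the cylinder with $TC_i=C_{i+n}$. Each wall has a level $a_i$, which depends on $\Delta$, and $a_n=a_0+2m$. Moreover $|a_{i+1}-a_i|\le m$, since an intermediate multiple of $m$ would produce a further wall between $C_i$ and $C_{i+1}$.

Let $j>0$ be the first index with $a_j=a_0+m$. Replace $\Delta$ by $2a_j-\Delta$ between $C_j$ and $C_n$. Then extend the result $T$-periodically from the region between $C_0$ and $C_n$. This preserves $\Phi$ and the parities. It also preserves the constraints, because the edges crossing $C_j$ and $C_n$ allow reflection. The new function has winding zero and determines $a_0,\dots,a_j$, and hence $j$. The map is thus injective, proving (b).
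\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hessian}]
Fix $\eta>0$. Let $Q$ be the quadratic polynomial in~\eqref{eq:alex}, as a function of $s+p$, with $\Sigma$ replaced by $\Sigma+\eta I$. On a small closed ball around $s$, the function $\sigma-Q$ has its unique maximum at $s$. Let $\omega_N$ maximize $-\log Z_N(\omega)-N^2Q(\omega/N)$ over $\omega/N$ in this ball. By~\eqref{eq:sigma}, $\omega_N/N\to s$. For fixed $z$ and large $N$, maximality gives
\[
Z_N(\omega_N+mz)Z_N(\omega_N-mz)\ge Z_N(\omega_N)^2\,e^{-m^2z\cdot(\Sigma+\eta I)z}.
\]
Apply Lemma~\ref{lem:fold} to finitely many terms at a time, and let $\eta\to0$. We obtain $\sum_{z\text{ primitive}}e^{-m^2z\cdot\Sigma z}\le2$. Every line through the origin has infinitely many primitive vectors within a bounded distance. So $\Sigma$ has no kernel.
\end{proof}

\section{Observations in Gaussian noise}\label{sec:noise}

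Let $X$ be a random vector with Gaussian tails in a finite-dimensional Euclidean space. Let $Z$ be an independent standard Gaussian vector, fix $t>0$, and put $\psi=X+\sqrt t\,Z$. For deterministic vectors $g,g'$, define
\[
S(g)=t^{-1/2}\,\E[\ip Zg\mid\psi],\qquad J(g)=\E S(g)^2,\qquad
\Gamma(g,g')=\E\Cov\big(\ip Xg,\ip X{g'}\mid\psi\big).
\]
The law of total variance and Gaussian integration by parts give
\begin{align}
J(g)&=t^{-1}\|g\|^2-t^{-2}\Gamma(g,g),\label{eq:J}\\
\E\big[S(g)f(\ip\psi\rho)\big]&=\ip g\rho\,\E f'(\ip\psi\rho)\label{eq:stein}
\end{align}
for smooth $f$ with bounded derivative. In particular $\sqrt J$ is a seminorm bounded by $t^{-1/2}\|\cdot\|$, and
\begin{equation}\label{eq:CR}
\E\big(\ip{\psi-\E\psi}\rho-S(g)\big)^2=\Var\ip X\rho+t\|\rho\|^2-2\ip\rho g+J(g).
\end{equation}

We also use the standard filtering identity behind stochastic localization~\cite{Eld}. Let $\xi,\xi'$ be real random variables with Gaussian tails, with $(X,\xi,\xi')$ independent of $Z$. Write $\E_\beta$ and $\Cov_\beta$ for conditioning on $X+\beta^{-1/2}Z$. Then
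\begin{equation}\label{eq:filter}
\frac{d}{d\beta}\,\E\big[\E_\beta\xi\;\E_\beta\xi'\big]=\E\ip{\Cov_\beta(\xi,X)}{\Cov_\beta(\xi',X)}.
\end{equation}
Indeed, if one observes $\beta X+B_\beta$ for a Brownian motion $B$, then $\E_\beta\xi$ is a martingale with diffusion coefficient $\Cov_\beta(\xi,X)$.

For random vectors with densities $p,q$, let $d=\|\sqrt p-\sqrt q\|_2$ be the Hellinger distance of their laws. Adding the same independent noise to both does not increase it. Also
\begin{equation}\label{eq:hel}
4d^2\le\int(p-q)\log(p/q),
\end{equation}
since the integrands satisfy this inequality pointwise. The next two estimates do not depend on the dimension.

\begin{lemma}\label{lem:shift}
For $0\le r\le1$ we have $\big|d(\psi+rg,\psi)-\tfrac r2\sqrt{J(g)}\big|\le Cr^2$, where $C$ depends only on an upper bound for $\|g\|^2/t$.
\end{lemma}

\begin{proof}
Put $\zeta=\ip Zg/\sqrt t$. The likelihood ratio of the two laws is $L=\E[\exp(r\zeta-\frac12r^2\E\zeta^2)\mid\psi]$. By Jensen's inequality, $\|L-1-rS(g)\|_2\le Cr^2$ and $\|L-1\|_4\le Cr$. Now use $|\sqrt L-1-\frac12(L-1)|\le\frac12(L-1)^2$.
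\end{proof}

A perturbation that cannot be predicted from the observation hardly changes its law, even if the perturbation depends on $X$.

\begin{lemma}\label{lem:invisible}
Let $\xi$ be a bounded random vector, with $(X,\xi)$ independent of $Z$. Then
\[
d(\psi+\xi,\psi)^2\le\frac{3}{2t}\,\sup_{0\le\theta\le1}\E\Big\|\E\big[\xi\bigm|X+\theta\xi+\sqrt{t/2}\,Z\big]\Big\|^2 .
\]
\end{lemma}

\begin{proof}
Let $p$ be the density of $Y=X+\theta\xi+\beta^{-1/2}Z$, and let $b(y)=\E[\xi\mid Y=y]$. Then $\partial_\theta p=-\Div(pb)$. Two integrations by parts give
\[
I(\theta,\beta):=\int\frac{(\partial_\theta p)^2}{p}
=\E\ip{b}{(-\nabla^2\log p)\,b}+\E\operatorname{tr}\big((Db)^2\big).
\]
Direct differentiation gives $-\nabla^2\log p\le\beta\,\mathrm{Id}$ and $Db=\beta\Cov(\xi,X+\theta\xi\mid Y)$. Write $\pi(\beta)=\E\|b(Y)\|^2$. By~\eqref{eq:filter}, $\pi$ is increasing and
\[
I(\theta,\beta)\le\beta\pi(\beta)+\beta^2\pi'(\beta).
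\]
Fisher information decreases when noise is added, so $I$ is increasing in $\beta$. Averaging over $\beta\in[1/t,2/t]$ yields $I(\theta,1/t)\le6\pi(2/t)/t$. Finally, $d\le\frac12\int_0^1\sqrt{I(\theta,1/t)}\,d\theta$.
\end{proof}

\part{Convergence to the Gaussian free field}

\section{Overview}

\subsection{Setup and main result}\label{sec:setup}

Fix $s\in U\setminus\mathbb Q^2$ satisfying~\eqref{eq:alex}; almost every $s\in U$ qualifies. Let $\T=\R^2/\Z^2$, and fix the following objects.
\begin{itemize}
\item A domain $D$ with Lipschitz boundary, and an open set $D'$ with $\overline D\subset D'\subset(0,1)^2$.
\item A smooth function $\kappa_0\ge0$ on $\T$ whose zero set is $\overline D$.
\item A smooth function $u_0$ on $\T$ which equals, on $D'$, a quadratic polynomial $q$ with invertible Hessian.
\item A centred Gaussian field $w$ on $\T$ with smooth samples, whose real Fourier coefficients are independent and non-degenerate. Its expectation is denoted by $\Ew$.
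\end{itemize}
For $M\ge1$ and $\delta>0$, set
\[
\kappa=M\kappa_0+M^{-1},\qquad \calA=-\Div(\Sigma\nabla)+\kappa,\qquad R=\calA^{-1},\qquad F=\calA u_0+\delta w .
\]
Let $\calE(g)=\int(\nabla g\cdot\Sigma\nabla g+\kappa g^2)$ be the quadratic form of $\calA$.

Functions on $\T$ are evaluated on the lattice at $x/N$. We write $\ip fg=N^{-2}\sum_xf(x)g(x)$, with the sum over one period. Given $w$ and $0<\eps\le1$, let $\P$ be the measure~\eqref{eq:model} on functions of winding $\lfloor Ns\rfloor$. In terms of $\varphi=h-s_N\cdot x$,
\[
\P[h]\propto W(h)\exp\big(-\tfrac12\ip{\kappa\varphi}\varphi+\eps N\ip F\varphi\big).
\]
The symbols $\E,\Var,\Cov$ refer to a fixed $w$. One may take $q$ to be a saddle with $\Div(\Sigma\nabla q)=0$. In $D'$, the potential then consists of springs attached to the surface $\eps Nu_0$ and the force $\eps\delta w/N$.

For a quantity $A$ depending on the four parameters, we write $A\rightsquigarrow a$ if
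\[
\lim_{M\to\infty}\ \limsup_{\delta\to0}\ \limsup_{\eps\to0}\ \limsup_{N\to\infty}\ |A-a|=0 .
\]

\begin{theorem}\label{thm:main}
For every continuous $\rho:\T\to\R$, we have $\Ew\Var\ip h\rho\rightsquigarrow\int_D\rho\,G_D\rho$ and
\[
\Ew\Big|\,\E\,e^{i\ip{h-\E h}\rho}-\exp\Big(-\frac12\int_D\rho\,G_D\rho\Big)\Big|\rightsquigarrow0 .
\]
There are sequences $M_N\to\infty$ and $\delta_N,\eps_N\to0$ along which both limits hold for all such $\rho$.
\end{theorem}

\subsection{Outline for Theorem~\ref{thm:main}}

We apply Section~\ref{sec:noise} to $X=\varphi$, with the inner product $\ip\cdot\cdot$ and the noise level
\[
t=M^{-3}.
\]
The theorem follows from two statements.

\begin{proposition}[Covariance]\label{prop:cov}
For fixed $M,\delta$ and continuous $\rho,\rho'$,
\[
\lim_{\eps\to0}\limsup_{N\to\infty}\Big|\Ew\Cov\big(\ip\varphi\rho,\ip\varphi{\rho'}\big)-\int\rho\,R\rho'\Big|=0 .
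\]
\end{proposition}

\begin{proposition}[Fisher information]\label{prop:fisher}
Let $g$ be continuous and piecewise linear, with compact support in $D$. Then $\Ew J(g)\rightsquigarrow\int\nabla g\cdot\Sigma\nabla g$.
\end{proposition}

Both proofs use positive association. Convexity of the $V_e$ is the FKG lattice condition, and single-site weights preserve it. Conditioning on a noisy observation of $\varphi$ only adds such weights. All covariances of heights are therefore non-negative, both under $\P$ and under the conditioned measures. Together with~\eqref{eq:filter}, this gives
\begin{equation}\label{eq:FKG}
0\le\E\Cov\big(\varphi(x),\varphi(y)\mid\psi\big)\le\Cov\big(\varphi(x),\varphi(y)\big).
\end{equation}
In particular,
\begin{equation}\label{eq:sup}
\Var\ip\varphi\rho\le\|\rho\|_\infty^2\Var\ip\varphi1 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\int\rho R\rho=\sup_g\big(2\int\rho g-\calE(g)\big)$. As $M\to\infty$ the maximizers are bounded in $H^1(\T)$. Their weak limits vanish outside $D$, and so belong to $H^1_0(D)$. Hence $\int\rho R\rho\to\int\rho\,G_D\rho$, and Proposition~\ref{prop:cov} gives the limit of the variance.

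Fix $\eta>0$. Choose $g$ as in Proposition~\ref{prop:fisher} with
\[
\int\nabla(g-G_D\rho)\cdot\Sigma\nabla(g-G_D\rho)\le\eta^2 .
\]
Put $Y=\ip{\psi-\E\psi}\rho$. By~\eqref{eq:CR} and the two propositions, $\Ew\E(Y-S(g))^2$ tends to this integral in the sense of $\rightsquigarrow$.

We finish by Stein's method. Let $\chi(\alpha)=\E e^{i\alpha Y}$. By~\eqref{eq:stein},
\[
|\chi'(\alpha)+\alpha\ip\rho g\chi(\alpha)|\le\|Y-S(g)\|_2,
\]
and therefore
\[
\big|\chi(1)-e^{-\ip\rho g/2}\big|\le e^{|\ip\rho g|/2}\,\|Y-S(g)\|_2 .
\]
Now $\chi(1)=e^{-t\|\rho\|^2/2}\,\E e^{i\ip{h-\E h}\rho}$ and $t\to0$. Also $\int\rho g\to\int\rho\,G_D\rho$ as $\eta\to0$. This proves the second limit.

A diagonal argument gives sequences that work for a countable dense set of $\rho$ containing the constant $1$. By~\eqref{eq:sup} they work for all $\rho$.
\end{proof}

\section{The limit shape and the covariance}

In this section and the next, $M$ and $\delta$ are fixed. Except in the proof of Proposition~\ref{prop:cov}, so is $w$.

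Let $u_\eps$ be the minimizer, over functions on $\T$, of
\[
\int\Big(\sigma(s+\nabla u)+\tfrac12\kappa u^2-\eps Fu\Big).
\]
It is unique because $\kappa>0$. Given the gradients of $h$, its additive constant is a discrete Gaussian variable of bounded variance. Together with the Lipschitz property, this bounds each $L^p(\P)$ norm of $\|\varphi\|_\infty/N$ by $C_p(1+\|F\|_\infty)$. Varadhan's lemma and (S2)--(S3) then give the following as $N\to\infty$.
\begin{itemize}
\item[(L1)] $\|\varphi/N-u_\eps\|_\infty\to0$ in $L^2(\P)$.
\item[(L2)] In every subsequential limit of the expected empirical profile, the measure at $y$ is $\mu_{s+\nabla u_\eps(y)}$, for almost every $y$ with $s+\nabla u_\eps(y)\in U$.
\end{itemize}

\begin{lemma}\label{lem:linear}
We have $\|u_\eps\|_{H^1}\le C\eps\|F\|_2$, and $u_\eps/\eps\to RF$ in $H^1(\T)$ as $\eps\to0$. The set where $s+\nabla u_\eps\notin U$ has measure $o(\eps^2)$.
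\end{lemma}

\begin{proof}
Let $\tilde\sigma(p)=\sigma(s+p)-\sigma(s)-\nabla\sigma(s)\cdot p$. By Proposition~\ref{prop:hessian}, convexity and the boundedness of $U$, we have $\tilde\sigma(p)\ge c|p|^2$ for all $p$. The function $z_\eps=u_\eps/\eps$ minimizes
\[
I_\eps(z)=\int\Big(\eps^{-2}\tilde\sigma(\eps\nabla z)+\tfrac12\kappa z^2-Fz\Big).
\]
Comparison with $z=0$ gives the first bound. Put $I(z)=\frac12\calE(z)-\int Fz$. Comparison with the smooth function $RF$ gives $\limsup I_\eps(z_\eps)\le I(RF)=\min I$.

Pass to a subsequence with $z_\eps\to z$ weakly in $H^1$. The set $B_\eps=\{|\nabla z_\eps|>\eps^{-1/2}\}$ has measure $O(\eps)$. So $p_\eps=\mathbb I_{B_\eps^c}\nabla z_\eps$ converges weakly to $\nabla z$. Using~\eqref{eq:alex} outside $B_\eps$, we get
\[
I_\eps(z_\eps)\ge I(z)+\frac12\int(p_\eps-\nabla z)\cdot\Sigma(p_\eps-\nabla z)+c\int_{B_\eps}|\nabla z_\eps|^2-o(1).
\]
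Hence $z=RF$ and the convergence is strong. Where $s+\nabla u_\eps\notin U$ we have $|\nabla z_\eps|\ge c/\eps$. The last claim thus follows from $\int_{B_\eps}|\nabla z_\eps|^2\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cov}]
By~\eqref{eq:sup} we may assume that $\rho,\rho'$ are trigonometric polynomials. Let $\zeta$ be the finite linear combination of Fourier coefficients of $w$ with $\Ew[\zeta w]=\rho'$. The derivative of $\E\ip\varphi\rho$ with respect to $w$, in the direction $\rho'$, is $\eps N\delta\Cov(\ip\varphi\rho,\ip\varphi{\rho'})$. Gaussian integration by parts therefore gives
\[
\Ew\Cov\big(\ip\varphi\rho,\ip\varphi{\rho'}\big)=\frac1{\eps N\delta}\,\Ew\big[\zeta\,\E\ip\varphi\rho\big].
\]
Let $N\to\infty$ using (L1), and then $\eps\to0$ using Lemma~\ref{lem:linear}. Both limits are dominated, by the bounds above. The result is $\delta^{-1}\Ew[\zeta\int\rho\,(u_0+\delta Rw)]=\int\rho R\rho'$.
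\end{proof}

\section{Translations as height shifts}

We first show that little information about $h$ reveals nothing about its local increments.

\begin{lemma}\label{lem:unpredictable}
Fix $\eps$, a vector $v\in k\Z^2$ and a continuous $f:\T\to\R$. Set $\xi(x)=h(x+v)-h(x)-f(x/N)$. Let $Y_N$ be random variables whose mutual information with $h$ is $o(N^2)$. Then
\[
\limsup_{N\to\infty}\E\big\|\E[\xi\mid Y_N]\big\|^2\le\int\big(v\cdot(s+\nabla u_\eps)-f\big)^2
+C\big(|v|+\|f\|_\infty\big)^2\,\big|\{s+\nabla u_\eps\notin U\}\big| .
\]
\end{lemma}

\begin{proof}
Let $h'$ be a conditionally independent copy of $h$ given $Y_N$. Then $\E\|\E[\xi\mid Y_N]\|^2=\E\ip{\xi(h)}{\xi(h')}$. The law of $(h,h')$ has relative entropy $o(N^2)$ with respect to $\P\otimes\P$.

Fix a box $\Lambda$, and place order $N^2$ non-adjacent $k\Z^2$-translates of it on the torus. Under $\P\otimes\P$ they are conditionally independent given the rest. By the chain rule and superadditivity, their conditional relative entropies sum to $o(N^2)$. The external potential affects the conditional law in one box by $o(1)$, as $\|\varphi\|_\infty/N$ is tight. Pinsker's inequality now applies. On average over the translates, the law of the pair in the box, given its boundary values, is within $o(1)$ of the product of two Gibbs kernels $\gamma_\Lambda$ of the potential $(V_e)$.

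Average over shifts of the packing, and take a subsequential limit of the expected empirical profile of the pair. At almost every $y$, the limit is a gradient Gibbs measure for the product specification. If $p=s+\nabla u_\eps(y)\in U$, both its marginals equal $\mu_p$ by (L2). For bounded local gradient functions $A$, it satisfies
\[
\E[A(h)A(h')]=\E[\gamma_\Lambda A(h)\,\gamma_\Lambda A(h')]\longrightarrow\mu_p(A)^2\qquad\text{as }\Lambda\uparrow\Z^2,
\]
by the tail triviality in (S2). Take $A=h(x+v)-h(x)-f(y)$, whose mean is $v\cdot p-f(y)$. At the remaining $y$, use the Lipschitz bound on $\xi$.
\end{proof}

\begin{proposition}\label{prop:translation}
Let $a\in\R^2$, $b\in\R$ and $g=a\cdot\nabla RF+b$. Then
\[
\limsup_{\eps\to0}\ \limsup_{N\to\infty}\ J(g)\le\calE(g).
\]
\end{proposition}

\begin{proof}
Fix $0<r\le1$. Since $s\notin\mathbb Q^2$, the numbers $s\cdot v$ with $v\in k\Z^2$ are dense modulo one. We can therefore choose $v=v_\eps\in k\Z^2$ and $n=n_\eps\in\Z$ such that
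\[
\eps v\to ra,\qquad s\cdot v-n\to rb\qquad\text{as }\eps\to0 .
\]
Let $\tilde h=h(\cdot+v)-n$, and put $\tilde\varphi=\tilde h-s_N\cdot x$. Thus $\tilde\varphi=\varphi(\cdot+v)+\beta_N$, where $\beta_N=s_N\cdot v-n$. Let $\tilde\psi=\tilde\varphi+\sqrt t\,Z$. By Lemma~\ref{lem:linear},
\begin{equation}\label{eq:meanshift}
v\cdot(s+\nabla u_\eps)-n\to rg\qquad\text{in }L^2(\T).
\end{equation}
All limits below are taken as $N\to\infty$ and then $\eps\to0$.

\emph{Step 1: the translation looks like a shift by $rg$.}
Apply Lemma~\ref{lem:invisible} to $X=\varphi+rg$ and
\[
\xi=\tilde\varphi-\varphi-rg=h(\cdot+v)-h-(n+rg).
\]
The mutual information between $h$ and $X+\theta\xi+\sqrt{t/2}\,Z$ is at most $t^{-1}\E\|X+\theta\xi-\E[X+\theta\xi]\|^2$. This is $o(N^2)$ uniformly in $\theta$, by (L1) and the boundedness of $\xi$. So Lemma~\ref{lem:unpredictable} applies with $f=n+rg$, along any sequence $\theta_N$. Its first term tends to zero by~\eqref{eq:meanshift}. Its second term is $O(\eps^{-2})\,o(\eps^2)$ by Lemma~\ref{lem:linear}. Hence
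\begin{equation}\label{eq:step1}
d(\tilde\psi,\psi+rg)\to0 .
\end{equation}

\emph{Step 2: the cost of the translation.}
Put $\tilde\kappa=\kappa(\cdot+v/N)$ and $\tilde F=F(\cdot+v/N)$. The weight $W$ is invariant under $h\mapsto\tilde h$. So the law of $\tilde\varphi$ has a density proportional to $e^{L}$ with respect to that of $\varphi$, where
\[
L(\phi)=-\tfrac12\ip{(\tilde\kappa-\kappa)\phi}\phi+\ip{\beta_N\tilde\kappa+\eps N(\tilde F-F)}\phi .
\]
By~\eqref{eq:hel},
\[
4\,d(\tilde\varphi,\varphi)^2\le\E[L(\tilde\varphi)-L(\varphi)]
=\E\Big\langle\tilde\varphi-\varphi,\ -\tfrac12(\tilde\kappa-\kappa)(\tilde\varphi+\varphi)+\beta_N\tilde\kappa+\eps N(\tilde F-F)\Big\rangle .
\]
Let $N\to\infty$. The first entry is bounded. By (L1) and summation by parts, it converges weakly to the left side of~\eqref{eq:meanshift}. By (L1) again, the second entry converges uniformly to
\[
-(v\cdot\nabla\kappa)\,u_\eps+(s\cdot v-n)\,\kappa+\eps v\cdot\nabla F .
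\]
As $\eps\to0$, this tends in $L^2$ to $r\big(-(a\cdot\nabla\kappa)RF+b\kappa+a\cdot\nabla F\big)$. Differentiating $\calA RF=F$ shows that the limit equals $r\calA g$. Therefore
\begin{equation}\label{eq:step2}
\limsup d(\tilde\psi,\psi)\le\limsup d(\tilde\varphi,\varphi)\le\tfrac r2\sqrt{\calE(g)} .
\end{equation}

By~\eqref{eq:step1},~\eqref{eq:step2} and Lemma~\ref{lem:shift}, we have $\limsup\sqrt{J(g)}\le\sqrt{\calE(g)}+2Cr$. Let $r\to0$.
\end{proof}

\section{Proof of the Fisher information bound}

For a Lipschitz function $g$ on $\T$, define the \emph{defect}
\[
\Theta(g)=\Ew J(g)-\calE(g).
\]
Call $g$ \emph{exact} if $\Theta(g)\rightsquigarrow0$.

\begin{lemma}\label{lem:lower}
For every Lipschitz $g$, we have $\min\{\Theta(g),0\}\rightsquigarrow0$.
\end{lemma}

\begin{proof}
Let $f$ be $g$ mollified at scale $1/M$. The left side of~\eqref{eq:CR} is non-negative. Use this with $\rho=\calA f$, together with Proposition~\ref{prop:cov}. After the limits in $N$ and $\eps$, we find that $\Ew J(g)$ is at least
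\[
2\int g\,\calA f-\calE(f)-t\|\calA f\|_2^2=\calE(g)-\calE(g-f)-t\|\calA f\|_2^2 .
\]
We have $\|g-f\|_\infty\le C/M$ and $\nabla f\to\nabla g$ in $L^2$, so $\calE(g-f)\to0$. Also $\|\calA f\|_2\le CM$, while $t=M^{-3}$.
\end{proof}

\begin{lemma}\label{lem:lattice}
Let $\Psi:\R^2\to\R$ be continuous and piecewise linear, with finitely many pieces. Then $\Psi(\nabla u_0)$ is exact.
\end{lemma}

\begin{proof}
First let $\Psi$ be affine, so that $g=\Psi(\nabla u_0)=a\cdot\nabla u_0+b$. Since $RF=u_0+\delta Rw$, Proposition~\ref{prop:translation} applies to $g+\delta\,a\cdot\nabla Rw$ for each $w$. Recall that $\sqrt J$ is a seminorm bounded by $t^{-1/2}\|\cdot\|$. We may thus average over $w$ by the reverse Fatou lemma, and let $\delta\to0$. This gives $\max\{\Theta(g),0\}\rightsquigarrow0$, and $g$ is exact by Lemma~\ref{lem:lower}.

Next, for any $g,g'$, Equations~\eqref{eq:J} and~\eqref{eq:FKG} give
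\[
J(g\vee g')+J(g\wedge g')-J(g)-J(g')=-2t^{-2}\,\Gamma\big((g-g')_+,(g-g')_-\big)\le0 .
\]
The same combination of values of $\calE$ vanishes, because $\calE$ is local. Hence
\[
\Theta(g\vee g')+\Theta(g\wedge g')\le\Theta(g)+\Theta(g').
\]
By Lemma~\ref{lem:lower}, the maximum and minimum of two exact functions are exact. Every $\Psi$ as in the statement is a finite maximum of finite minima of affine functions~\cite{Ovc}, which concludes the proof.
\end{proof}

On a torus $\nabla u_0$ is never injective. It remains to separate $D$ from the other places where $u_0$ has the same gradients. This is where the springs are used.

\begin{proof}[Proof of Proposition~\ref{prop:fisher}]
Extend $g$ by zero to $\R^2$. The map $\nabla q$ is an affine bijection, so $\Psi=g\circ(\nabla q)^{-1}$ is piecewise linear. On $\T$ we have $\Psi(\nabla u_0)=g+g^*$, where $g^*$ is Lipschitz and vanishes on $D'$. The supports of $g$ and $g^*$ are disjoint, so~\eqref{eq:J} gives
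\begin{equation}\label{eq:split}
\Theta(g+g^*)=\Theta(g)+\Theta(g^*)-2t^{-2}\,\Ew\Gamma(g,g^*).
\end{equation}
By~\eqref{eq:FKG}, $|\Gamma(g,g^*)|\le\Cov(\ip\varphi{|g|},\ip\varphi{|g^*|})$. By Proposition~\ref{prop:cov}, the average of this covariance tends to $\int|g^*|\,z$, where $z=R|g|$.

The norm $\|z\|_2$ is bounded uniformly in $M$, since $\kappa\ge\kappa_0$. Outside $D$ we have $\calA z=0$. Test this equation against $\chi^2z$, where $\chi$ is smooth and compactly supported in $\T\setminus\overline D$. This gives
\[
M\int\kappa_0\chi^2z^2\le C\int|\nabla\chi|^2z^2 .
\]
Iterating with nested cutoffs that equal one on $\T\setminus D'$, we get $\|z\|_{L^2(\T\setminus D')}=O(M^{-j})$ for every $j$. Since $t^{-2}=M^6$, the last term of~\eqref{eq:split} is $\rightsquigarrow0$.

By Lemma~\ref{lem:lattice} we now have $\Theta(g)+\Theta(g^*)\rightsquigarrow0$. Lemma~\ref{lem:lower}, applied to both terms, gives $\Theta(g)\rightsquigarrow0$. Finally $\kappa=1/M$ on $D$, so $\calE(g)\to\int\nabla g\cdot\Sigma\nabla g$. This proves the proposition, and completes the proof of Theorem~\ref{thm:main}.
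\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.
\bibitem{ADHLM} E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers and I.~Manolescu. Conformal invariance of the six-vertex model's height function. arXiv:2610.07454.
\bibitem{BPR} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez. The Discrete Gaussian model, I and II. \emph{Ann. Probab.} 52, 2024.
\bibitem{DKLM} H.~Duminil-Copin, K.~K.~Kozlowski, P.~Lammers and I.~Manolescu. Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$. arXiv:2603.06268.
\bibitem{Eld} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23, 2013.
\bibitem{GMT} A.~Giuliani, V.~Mastropietro and F.~Toninelli. Non-integrable dimers: universal fluctuations of tilted height profiles. \emph{Comm. Math. Phys.} 377, 2020.
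\bibitem{Kar} A.~M.~Karrila. Logarithmic delocalization of random Lipschitz functions on honeycomb and other lattices. arXiv:2309.14895.
\bibitem{Ken} R.~Kenyon. Dominos and the Gaussian free field. \emph{Ann. Probab.} 29, 2001.
\bibitem{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield. Dimers and amoebae. \emph{Ann. of Math.} 163, 2006.
\bibitem{LL1} B.~Laslier and E.~Lubetzky. Tilted Solid-On-Solid is liquid: scaling limit of SOS with a potential on a slope. arXiv:2409.08745.
\bibitem{LL2} B.~Laslier and E.~Lubetzky. GFF for 3D Ising interfaces in three moves of Tetris. arXiv:2611.16943.
\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.
\bibitem{OA1} OpenAI. The Gaussian free field limit of the balanced six-vertex model with variance multiplier $1/\arcsin(c/2)$. Preprint, github.com/openai/math, 2026.
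\bibitem{OA2} OpenAI. Gaussian free-field limits of weighted integer Lipschitz heights. Preprint, github.com/openai/math, 2026.
\bibitem{OS} S.~Ott and F.~Schweiger. Quantitative delocalization for solid-on-solid models at high temperature and arbitrary tilt. arXiv:2505.16804.
\bibitem{Ovc} S.~Ovchinnikov. Max-min representation of piecewise linear functions. \emph{Beitr\"age Algebra Geom.} 43, 2002.
\bibitem{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304, 2005. arXiv:math/0304049.
\bibitem{Sta} A.~J.~Stam. Some inequalities satisfied by the quantities of information of Fisher and Shannon. \emph{Information and Control} 2, 1959.
\end{thebibliography}

\end{document}
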